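# TRANSASYMPTOTIC MATCHING AND PAINLEVÉ I UNIVERSALITY FOR NONINTEGRABLE SCHRÖDINGER EQUATIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Dubrovin, Grava, Klein and Moro conjectured that semiclassical solutions of focusing nonlinear Schrödinger equations, integrable or not, are described near a gradient catastrophe by the tritronquée solution of Painlevé's first equation. We prove this for general analytic nonlinearities, under two conditions that involve only the dispersionless limit. The description holds up to the time that corresponds to the first pole of the tritronquée. We verify the conditions for the quintic equation with datum $\operatorname{sech}x$. We also verify them for open sets of weakly modulated plane waves, for a class of nonlinearities that contains every focusing power. The proof combines transasymptotic matching at complex branch points with an energy identity in a shrinking strip.

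## 1. INTRODUCTION AND NOTATIONS

This paper concerns the limit $\varepsilon\to0$ of

$$(1.1)\qquad i\varepsilon\psi_t+\tfrac12\varepsilon^2\psi_{xx}+f(|\psi|^2)\psi=0,\qquad \psi(x,0)=\sqrt{\rho_{in}(x)}\,e^{iS_{in}(x)/\varepsilon}$$

where $f$ is real analytic, $x\in\mathbb X=\mathbb R$ or $\mathbb R/2\pi\mathbb Z$, and $0<\rho_{in}\in L^1(\mathbb X)$. Put $\rho=|\psi|^2=e^m$, $u=\varepsilon\Im(\psi_x/\psi)$ and $n=\varepsilon m_x/2$. Then

$$(1.2)\qquad \begin{aligned}&\rho_t+(\rho u)_x=0\\ &u_t+\big(\tfrac12u^2-f(\rho)-\tfrac12n^2\big)_x=\tfrac\varepsilon2n_{xx}\\ &n_t+(un)_x=-\tfrac\varepsilon2u_{xx}\end{aligned}$$

Formally, $U=(m,u)$ tends to the solution $\hat U=(\hat m,\hat u)$, with the same data, of

$$(1.3)\qquad \hat U_t+A(\hat U)\hat U_x=0,\qquad A=\begin{pmatrix}u&1\\-c^2&u\end{pmatrix},\qquad c^2=\rho f'(\rho)$$

In the focusing case $f'>0$ this system is elliptic. Its Riemann invariants $r=\int c\,dm+iu$ and $s=\int c\,dm-iu$ travel with the complex speeds $\lambda=u-ic$ and $\mu=u+ic$, respectively. We have

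$$(1.4)\qquad i\lambda_r=\nu,\qquad i\lambda_s=\nu-1,\qquad \nu=\frac34+\frac{\rho f''}{4f'}$$

The gradient of $\hat U$ typically becomes infinite in finite time. The problem is to describe $\psi$ at that moment.

1.1. **Notes on the universality conjecture.** Painlevé's first equation $\Omega''=6\Omega^2-\zeta$ has a unique solution, the tritronquée, such that

$$(1.5)\qquad \Omega(\zeta)=-\sqrt{\zeta/6}+O(\zeta^{-2})$$

as $\zeta\to\infty$ in closed subsectors of $|\arg\zeta|<4\pi/5$ (see [13]). It has no poles in this sector or at the origin [7].

Following Dubrovin's conjecture for scalar equations [9], Dubrovin, Grava and Klein [10] predicted that $\Omega$ describes the cubic equation near a generic catastrophe. With Moro [11] they extended the conjecture to general $f$ and tested it numerically on the quintic equation.

Universality was proved for KdV by Claeys and Grava [5], where another transcendent appears. It was proved for classes of solutions of the cubic equation by Bertola and Tovbis [3], and for sine-Gordon by Lu and Miller [15]. These proofs use Riemann–Hilbert problems, and so require integrability. For nonintegrable focusing equations, convergence to (1.3) is known for analytic data and short times [12, 17]. We know of no earlier result for such an equation that reaches the catastrophe.

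1.2. **Heuristic discussion of the matching.** The guiding idea is due to Costin [6]. When an expansion becomes disordered, its terms of equal size are summed into a function of one new variable, and the singularities of this function locate those of the solution. If the terms are positive, the first singularity lies on the positive axis. We use this idea twice.

First, modulate a plane wave with $c=1$ by a relative amount $\kappa\cos x$. The dominant terms of the solution of (1.3) are powers of $\xi_\pm=\frac12\nu\kappa te^{t\mp ix}$. They sum to $\nu tr\approx G(\xi_+)$ and $\nu ts\approx G(\xi_-)$, where

$$(1.6)\qquad G(\xi)=\sum_{k\ge1}\frac{k^{k-1}}{k!}\xi^k,\qquad Ge^{-G}=\xi$$

The same function occurs in Moore's analysis of vortex sheets [16, 4]. Its branch point $\xi=1/e$ gives two branch points $x_*(t)$, $\overline{x_*(t)}$ of $\hat U$, and the catastrophe is their collision. Since the coefficients in (1.6) are positive, no characteristic on the line $\Im x=\Im x_*$ descends faster than $x_*$. Thus no information enters the strip between the branch points.

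Second, let $X=i(x-x_*)$. In the expansion of $U$ in powers of $\varepsilon^2$, the $k$-th term has size $\varepsilon^{2k}X^{1/2-5k/2}$. All terms are comparable when $X\sim\varepsilon^{4/5}$, and their leading parts form the asymptotic series of $\Omega$.

The difficulty is stability, since on the real axis errors can grow like $e^{Ct/\varepsilon}$. We measure them instead by an area integral over the strip. Because (1.2) consists of conservation laws, this integral changes mainly through a boundary flux. The flux has the right sign except within $O(\varepsilon^{4/5})$ of the branch points, where dispersion makes up the deficit.

Estimates in shrinking complex domains are classical (see [1]). The extra unknown $n$ is borrowed from the theory of Euler–Korteweg systems [2]. An inner region at a complex singularity of a different PDE was analyzed in [8].

## 2. Main results

*Notations.* Let $\Sigma_\delta=\{|\Im x|<\delta\}$ and $g^\dagger(x)=\overline{g(\bar x)}$. We call $\hat U$ *regular* on a set of points $(x,t)$ if it is holomorphic in $x$ on a uniform neighborhood of that set, and on this neighborhood, uniformly in $t$:

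- $\hat\rho=e^{\hat m}$ stays in a compact subset of the domain of holomorphy of $f$;
- $\hat u$ and $\hat m_x$ are bounded;
- $\hat\rho$, $\hat u_x$ and $\hat m_{xx}$ are square integrable.

The first hypothesis is the generic (elliptic umbilic) catastrophe of [10, 11].

**(A)** $\hat U$ is continuous on $\mathbb X\times[0,t_0]$, and regular outside every neighborhood of one point $(x_0,t_0)$. Values at this point carry the subscript $0$, and $c_0>0$. Near this point, the inverse of $(x,t)\mapsto(r,s)$ is given by functions $\mathsf x,\mathsf t$ holomorphic at $(r_0,s_0)$, where $\mathsf t_r=\mathsf t_s=0$ and $\mathsf t_{rr}\ne0$.

From now on $\nu$ is the value of (1.4) at $\rho_0$. By Lemma 3 below, (A) gives a number $a\neq0$ such that, for real $x$ and $t\le t_0$,

$$(2.1)\qquad r=r_0-a\sqrt Z+O(|Z|),\qquad Z=c_0(t_0-t)+i\big(x-x_0-u_0(t-t_0)\big)$$

It also gives the branch point $x_*(t)$ for $t$ near $t_0$. The second hypothesis says that the catastrophe is a peak of $c$, and is not too asymmetric.

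**(B)** For every $\eta>0$, $\sup_{|x-x_0|\ge\eta}c^2(x,t_0)<c_0^2$. Also $\nu>1/2$, and

$$\min(\nu,2\nu-1)\,\Re a>\max(\nu,2\nu-1)\,|\Im a|$$

The third says that the strip between the branch points is determined by the data.

**(C)** For each $t_1<t_0$ close to $t_0$ and each $\delta_1<\Im x_*(t_1)$, there is a decreasing, piecewise $C^1$ function $\delta$ on $[0,t_1]$ with $\delta(t_1)\ge\delta_1$, such that $\hat U$ is regular on $\{|\Im x|\le\delta(t)\}$ and

$$(2.2)\qquad \dot\delta(t)<\inf_{\Im x=\delta(t)}\min(\Im\lambda,\Im\mu)$$

Define

$$\theta=\Big(\frac{\sqrt6}{4c_0\nu a}\Big)^{2/5},\qquad \sigma_*=\inf\{-\Re(\theta\zeta):\ \zeta\text{ is a pole of }\Omega\}$$

By (B), $|\arg a|<\pi/4$. Hence $|\arg\theta|<\pi/10$, and $\sigma_*>0$ by [7].

**Proposition 1.** *Assume (A), (B), (C). Fix $0\le\sigma_0<\sigma_*$ and $R>0$. The following hold for all small $\varepsilon$.*

*(i) (Lifespan.) The solution of (1.1) is smooth and has no zeros for $0\le t\le t_0+\sigma_0\varepsilon^{4/5}/c_0$.*

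*(ii) (Convergence up to the catastrophe.) On $\mathbb X\times[0,t_0]$ we have $|\rho-\hat\rho|+|u-\hat u|\le C\varepsilon^{2/5}$.*

*(iii) (Universality.) Uniformly for $|Z|\le R\varepsilon^{4/5}$ and $\Re Z\ge-\sigma_0\varepsilon^{4/5}$,*

$$(2.3)\qquad \frac{c_0}{\rho_0}(\rho-\rho_0)+i(u-u_0)=\varepsilon^{2/5}a\sqrt{6\theta}\;\Omega\Big(\frac{Z}{\theta\varepsilon^{4/5}}\Big)+O(\varepsilon^{3/5})$$

**Proposition 2.** *Conditions (A), (B), (C) hold in each of the following cases.*

*(i) (Quintic equation.) Let $\mathbb X=\mathbb R$, $f=\rho^2/2$, $S_{in}=0$, and let $\rho_{in}$ have a nonnegative Fourier transform. With $H(\alpha)=\rho_{in}(i\alpha)$, assume $\alpha_0H'(\alpha_0)=H(\alpha_0)$ for some $\alpha_0>0$. Assume that on a strip wider than $\Sigma_{\alpha_0}$ the datum is regular and $\sup|\arg\rho_{in}|<\pi/2$. In particular one may take $\psi(x,0)=\operatorname{sech}x$.*

*(ii) (Modulated plane waves.) Let $\mathbb X=\mathbb R/2\pi\mathbb Z$, and assume $f'>0$ and $(\rho f')'>0$ at some $\rho_b>0$. Take $\rho_{in}=\rho_b(1+\kappa\cos x)$ and $S_{in}=0$, with $\kappa>0$ small enough. One may also take any real data for which $(\rho_{in},S_{in}')$ is within $\kappa^2$ of these on $\Sigma_{\ln(1/\kappa)}$.*

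*(iii) (Restarted data.) Take any solution of (1.3) satisfying (A) and (B), and use as data its values at a fixed time $t<t_0$ close enough to $t_0$.*

**Notes.** (1) Formula (2.3) is the conjectured asymptotics. Case (ii) includes $f=\rho^q$ for every $q>0$.

(2) Conditions (B) and (C) are not part of the conjecture, and we do not decide it for data that violate them. The remainder expected in [10, 11] is $O(\varepsilon^{4/5})$, which is smaller than ours.

(3) We make no claim at or after the time of the first pole. There the cubic equation forms a bounded spike [3], while computations for the quintic equation indicate blow-up [11].

## 3. Proofs and further results

In §§ 3.1–3.4 we take $x_0=u_0=r_0=s_0=0$, using the Galilean invariance of (1.2). Constants $C$ do not depend on $\varepsilon$, and $\eta$ denotes small positive constants.

3.1. **The branch points.** Let $\tau=t_0-t$ and $\varrho=(\tau+|x|)^{1/2}$. Values at $x_*(t)$ carry the subscript $*$.

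**Lemma 3.** *Assume (A). Then (2.1) holds with $a^{-2}=-c_0\mathsf t_{rr}(0,0)$. For small $\tau>0$ there is a point $x_*=ic_0\tau+O(\tau^{3/2})$ with the following properties. Put $X=i(x-x_*)$ and $Y=-i(x-\bar x_*)$. Then $\hat U$ is holomorphic for small $x$ with $|\arg X|,|\arg Y|<2\pi/3$, and*

$$(3.1)\qquad \partial_Xr=-\frac{a}{2\sqrt X}(1+O(\varrho)),\qquad \partial_Ys=-\frac{\bar a}{2\sqrt Y}(1+O(\varrho))$$

*Moreover $\dot x_*=\lambda_*$ and $\dot U_*=O(\tau^{-1/2})$.*

*Proof.* The inverse functions satisfy

$$(3.2)\qquad \mathsf x_r=\mu\mathsf t_r,\qquad \mathsf x_s=\lambda\mathsf t_s,\qquad(\lambda-\mu)\mathsf t_{rs}=\mu_s\mathsf t_r-\lambda_r\mathsf t_s$$

As in [14], we use an integrating factor. Let $P=\phi\,\mathsf t_r$, where $\phi_s=-\phi\mu_s/(\lambda-\mu)$ and $\phi(r,0)=c_0a$. Then $P_s$ is a holomorphic multiple of $\mathsf t_s$, and $P=-r/a$ to first order. Define $Q$ from $\mathsf t_s$ in the conjugate way. The pair $(P,Q)$ is a local coordinate system. By (3.2),

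$$(\mu-\lambda)\mathsf t_r\,dr=d\mathsf x-\lambda\,d\mathsf t,\qquad(\lambda-\mu)\mathsf t_s\,ds=d\mathsf x-\mu\,d\mathsf t$$

It follows that

$$(3.3)\qquad d(P^2,Q^2)=\big(I+O(|P|+|Q|)\big)\,d(Z,Z^\dagger)$$

On the real solution $Q=\bar P$, so $P^2=Z+O(|P|^3)$. Fix the sign of $a$ so that $P\sim\sqrt Z$ there. This proves (2.1).

Restrict $(P^2,Q^2)$ to the product of two small sectors $|\arg|\le3\pi/4$, with principal square roots. By (3.3), the map $(P^2,Q^2)\mapsto(Z,Z^\dagger)$ is the identity plus a map with small Lipschitz constant. Extend the latter to $\mathbb C^2$ with small Lipschitz constant, and invert.

For fixed $t$, the function $P^2$ of $x$ then has exactly one zero $x_*$, and $Q^2\approx2c_0\tau$ there. By symmetry $Q^2$ vanishes at $\bar x_*$. The ratios $P^2/X$ and $Q^2/Y$ are close to $1$. Hence, in the stated region, the inverse takes values in the original sectors and is holomorphic.

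Integrating (3.3) gives the expansion of $x_*$, as well as $P^2=X(1+O(\varrho))$ and $Q^2=Y(1+O(\varrho))$. Now (3.1) follows from $r_x=\phi/((\mu-\lambda)P)$ and its conjugate. Finally, the curve $P=0$ is parametrized analytically by $Q\sim\sqrt{2c_0\tau}$, and $d\mathsf x=\lambda\,d\mathsf t$ on it. □

**Lemma 4.** *Assume (A), (B). There are $\beta_0,\eta>0$ such that, for small $|x|$ and $\tau$,*

$$(3.4)\qquad \Im(\lambda-\lambda_*)\ge\beta_0|X|^{1/2}\qquad\text{if }0\le\Re X\le\eta\tau$$

*Proof.* Put $D=X+Y=2\Im x_*$. By (1.4) and (3.1), the left side equals $N(X)+O(\varrho|X|^{1/2})$, where

$$N(X)=\Re\big[\nu a\sqrt X+(\nu-1)\bar a(\sqrt{D-X}-\sqrt D)\big]$$

For $k>0$ we have $\sqrt{D+ik}-\sqrt D=(b_1+ib_2)\sqrt{k/2}$ with $b_1,b_2\in[0,1]$. Hence

$$N(\pm ik)=\sqrt{k/2}\,\big[(\nu+(\nu-1)b_1)\Re a\mp(\nu+(\nu-1)b_2)\Im a\big]$$

Both coefficients lie between $\nu$ and $2\nu-1$. So (B) gives $N(\pm ik)\ge C^{-1}\sqrt k$.

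Now let $X=g\pm ik$ with $0\le g\le\eta\tau$. The first term of $N$ increases with $g$, because $|\arg a|<\pi/4$. The second changes by $O(\sqrt{\eta g})$. Up to this error, $N\ge C^{-1}\sqrt k$, and also $N\ge C^{-1}\sqrt g-C\sqrt k$. A convex combination of the two bounds gives (3.4) for small $\eta$. □

3.2. **Energy in a strip.** Write (1.2) as $W_t+F(W)_x=\frac\varepsilon2JW_{xx}$, where $W=(\rho,u,n)$ and $Jv=(0,v_3,-v_2)$. Let $U^a=(m^a,u^a)$ be an approximate solution, holomorphic on $\overline{\Sigma_{\delta(t)}}$ and real for real $x$. Put $W^a=(\rho^a,u^a,n^a)=(e^{m^a},u^a,\frac\varepsilon2m^a_x)$ and

$$\mathcal R=U^a_t+A(U^a)U^a_x-\big(0,\tfrac{\varepsilon^2}4(m^a_{xxx}+m^a_xm^a_{xx})\big)$$

The error $V=W-W^a$ satisfies $V=V^\dagger$ and

$$(3.5)\qquad V_t+\big(F(W)-F(W^a)\big)_x=\tfrac\varepsilon2JV_{xx}-\mathcal F,\qquad\mathcal F=(\rho^a\mathcal R_1,\ \mathcal R_2,\ \tfrac\varepsilon2\partial_x\mathcal R_1)$$

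Let $\Sigma^+$ be the upper half of the strip and $\Gamma$ its upper edge. We use the product $\langle v,w\rangle=\omega^2v_1\bar w_1+v_2\bar w_2+v_3\bar w_3$, where the Lipschitz weight $\omega(\Re x,t)$ is bounded above and away from zero. The norm $\|\cdot\|$ is that of $L^2(\Sigma^+)$ with respect to area.

Write $\partial_x^{k+1}(F(W)-F(W^a))=(BV^{(k)})_x+\mathcal C_k$. For $k=0$ we take $B=\int_0^1DF(W^a+yV)\,dy$, so that $\mathcal C_0=0$. For $k\ge1$ we take $B=DF(W)$.

**Lemma 5.** *With $\mathcal Q(v)=-\dot\delta|v|^2+\Im\langle Bv,v\rangle$,*

$$(3.6)\qquad \frac d{dt}\|V^{(k)}\|^2\le-\int_\Gamma\mathcal Q(V^{(k)})+C\|\nabla_{x,t}\omega\|_\infty\|V^{(k)}\|^2+2\iint_{\Sigma^+}\big|\langle\mathcal F^{(k)}+\mathcal C_k,V^{(k)}\rangle\big|$$

*Proof.* The operator $J\partial_x^2$ is skew on every horizontal line. Let $\partial$ be the Wirtinger derivative. For holomorphic $v$ we have $\partial\bar v=0$. So $\langle(Bv)_x,v\rangle=\partial\langle Bv,v\rangle$, up to a term containing $\partial\omega$. Integrate over the whole strip. By symmetry, its two halves contribute equally, and so do its two edges. □

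Suppose $B=DF(\rho,u,0)$. A direct computation shows that the Hermitian form $\mathcal Q$ has the eigenvalues

$$(3.7)\qquad -\dot\delta+\Im u+\{0,\pm c_\omega\},\qquad c_\omega^2=(\Re c)^2+\tfrac14\big(\omega|\rho|-|f'|/\omega\big)^2$$

The choice

$$(3.8)\qquad\omega^2=\frac{|f'|+\eta}{|\rho|+\eta}$$

gives $c_\omega=|\Re c|+O(\sqrt\eta)$. The lowest eigenvalue is then $-\dot\delta+\min(\Im\lambda,\Im\mu)+O(\sqrt\eta)$.

We also need three inequalities for holomorphic $g$. By Plancherel's theorem, $\int|g(x+iy)|^2dx$ is convex in $y$. Hence

$$(3.9)\qquad\sup_{0\le y\le\delta}\int|g(x+iy)|^2dx\le\int_\Gamma|g|^2+\frac1\delta\iint_{\Sigma_\delta}|g|^2$$

If $g=g^\dagger$, the line integral is even in $y$, so it increases for $y\ge0$. For $0<b\le\delta$ this gives

$$(3.10)\qquad\|g^{(k)}\|^2\le Cb\int_\Gamma|g^{(k)}|^2+Cb^{-2k}\|g\|^2$$

$$(3.11)\qquad\int_\Gamma|g|^2\le Cb^2\int_\Gamma|g'|^2+Cb^{-1}\|g\|^2$$

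For (3.10), use Cauchy's estimate below the height $\delta-b$. For (3.11), integrate $g'$ vertically above that height.

3.3. **The matched approximation.** Fix $\sigma\in(\sigma_0,\sigma_*)$ and put

$$h=\varepsilon^{4/5},\qquad M=(\sigma+1)/c_0,\qquad\gamma=(\beta_0/8)^2$$

We work on $t_1\le t\le t_0+\sigma_0h/c_0$, with $t_1<t_0$ fixed and close to $t_0$. Our strip must eventually pass the true branch points, so we use the delayed solutions

$$U_1=\hat U(x,t-Mh),\qquad U_2=\hat U(x,t-2Mh)$$

In §§ 3.3–3.4 *the quantities $\tau,x_*,X,Y,U_*$ are taken at time $t-Mh$*. Set

$$\ell=\gamma\tau^2+h,\qquad\delta=\Im x_*-\ell,\qquad d=|X|$$

Since $c_0\tau\ge(1+\sigma-\sigma_0)h$, we have $\delta\asymp\tau$ and $\ell\le C\delta$. On $\Sigma^+$ we have $\Re X\ge\ell$ and $|Y|\ge C^{-1}(\tau+d)$.

The inner solution is

$$p(X)=-a\sqrt{6\theta h}\;\Omega\Big(\frac{X-(\sigma+1)h}{\theta h}\Big)$$

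It has no poles in $\Re X\ge h$. By the choice of $\theta$, it satisfies

$$(3.12)\qquad\frac{\varepsilon^2}{8c_0}p'''+\nu\Big(pp'-\frac{a^2}2\Big)=0$$

Let $p_1=a\sqrt X$, $p_2=a\sqrt{X+(\sigma+1)h}$ and $\Theta=p-2p_1+p_2$. By (1.5), $\Theta=O(h^2d^{-3/2})$ for $\Re X\ge h$.

The vectors $\mathbf e=(1/(2c_*),-i/2)$ and $\mathbf l=(c_*,i)$ are right and left eigenvectors of $A(U_*)$ for $\lambda_*$, with $\mathbf l\cdot\mathbf e=1$. Define

$$(3.13)\qquad U^a=\tilde U-\Theta\,\mathbf e-\Theta^\dagger\bar{\mathbf e},\qquad\tilde U=2U_1-U_2$$

In the periodic case we sum $\Theta$ over its translates by $2\pi\mathbb Z$. On one period this adds a function that is $O(h^2)$ together with its derivatives, and changes none of the estimates below. By Lemma 3 we have on $\Sigma^+$, for $k\ge0$,

$$(3.14)\qquad|U^a-U_1|\le Ch^{1/2},\qquad\ell^k|\partial_x^kn^a|\le Ch^{1/2},\qquad|\partial_x^{k+1}W^a|\le C\ell^{-1/2-k}$$

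**Lemma 6.** *Let $\eta_0>0$ be small. On the part of $\Sigma^+$ where $|\Re x|\le\eta_0$,*

$$(3.15)\qquad\mathcal F=\varphi\cdot(\rho_*/c_*,\,i,\,0)+O(h^2d^{-3/2}\tau^{-1/2}),\qquad\varphi=O(h^2d^{-2})$$

*and each $x$-derivative costs a factor $d^{-1}$. On the rest of $\Sigma^+$, the $H^4$ norm of $\mathcal F$ is $O(h^2\tau^{-1/2})$.*

*Proof.* The estimates below hold on discs of radius $\eta d$, so Cauchy's formula controls the derivatives. Write $\mathsf E=h^2d^{-3/2}\tau^{-1/2}$.

Since $d\ge\gamma\tau^2$, we have $\varrho d^{-1/2}\le C\tau^{-1/2}$. Integrate (3.1) in $x$, and integrate $r_t=-\lambda r_x$, $s_t=-\mu s_x$ in $t$. This gives

$$(3.16)\qquad U_1-U_*=-p_1\mathbf e+O(d\tau^{-1/2}),\qquad U_1-U_2=(p_2-p_1)\mathbf e+O(h\tau^{-1/2})$$

The two left sides are also $O(d^{1/2})$ and $O(hd^{-1/2})$, respectively. In particular $U^a-U_*=-p\,\mathbf e+O(d\tau^{-1/2})$.

The $U_j$ solve (1.3), and $\Theta_t=-\lambda_*\Theta_x$. Therefore

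$$(3.17)\qquad\begin{aligned}\mathcal R={}&\big[A(\tilde U)\tilde U_x-2A(U_1)U_{1,x}+A(U_2)U_{2,x}\big]+\big[A(U^a)-A(\tilde U)\big]\tilde U_x\\&-\big[A(U^a)-\lambda_*\big]\mathbf e\,\Theta_x-\big(0,\tfrac{\varepsilon^2}4m^a_{xxx}\big)+O(\mathsf E)\end{aligned}$$

The remainder consists of the terms containing $\dot{\mathbf e}=O(\tau^{-1/2})$, the term $[A(U^a)-\bar\lambda_*]\bar{\mathbf e}\,\Theta^\dagger_x=O(h^2|Y|^{-2})$, and $\varepsilon^2m^a_xm^a_{xx}=O(\varepsilon^2d^{-2})$.

Let $\mathbf q=dA(U_*)[\mathbf e]\,\mathbf e$. The first bracket in (3.17) is a central second difference with increment $U_1-U_2$. By (3.16), the first three terms equal, up to $O(\mathsf E)$,

$$2(p_2-p_1)(p_2-p_1)_x\,\mathbf q,\qquad\Theta\,(2p_1-p_2)_x\,\mathbf q,\qquad p\,\Theta_x\,\mathbf q$$

Their sum is $(pp_x-2p_1p_{1,x}+p_2p_{2,x})\mathbf q$. Since $\partial_x=i\partial_X$ and $p_jp_j'=a^2/2$,

$$\mathcal R=i\Big(pp'-\frac{a^2}2\Big)\mathbf q-\Big(0,\frac{i\varepsilon^2}{8c_*}p'''\Big)+O(\mathsf E)$$

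By (3.12), both explicit terms are $O(\varepsilon^2d^{-5/2})=O(h^2d^{-2})$. We have $\mathbf l\cdot\mathbf q=\lambda_r(U_*)=-i\nu+O(\tau^{1/2})$ and $c_*=c_0+O(\tau^{1/2})$. So (3.12) gives

$$\mathbf l\cdot\mathcal R=O(\tau^{1/2}h^2d^{-2}+\mathsf E)=O(\mathsf E)$$

Thus $\mathcal R=\varphi\cdot(1/c_*,i)+O(\mathsf E)$. This implies (3.15), because $\rho^a=\rho_*+O(d^{1/2})$ and $\varepsilon h^2d^{-3}\le C\mathsf E$.

For $|\Re x|\ge\eta_0$ the solution $\hat U$ is regular. Each term of (3.17), including those in the remainder, then has $H^4$ norm $O(h^2)$. The terms containing $\dot{\mathbf e}$ carry an extra factor $\tau^{-1/2}$. □

3.4. **Proof of Proposition 1.**

*Step 1. The interval $[0,t_1]$.* Apply (C) with $\delta_1$ smaller than the undelayed $\Im x_*(t_1)$ by $\frac12\gamma(t_0-t_1)^2$. On the resulting strips take $U^a=\hat U$, so that $\|\mathcal F\|_{H^4}\le C\varepsilon^2$. Use the weight (3.8), evaluated on $\Gamma$.

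By (2.2) and (3.7), $\mathcal Q>0$ as long as $\varepsilon$ and $\|V\|_{H^4}$ are small. Lemma 5, Gronwall's inequality and Lemma 7 in the appendix show that the solution exists up to $t_1$, with $\|V\|_{H^4}\le C\varepsilon^2$.

At $t_1$ we switch to the narrower strip and the approximation of § 3.3. This changes $W^a$ by $O(h^2)$ in $H^4$. Put $\Lambda v=(c_*/\rho_*)v_1-iv_2$ and

$$\mathcal E=\sum_{k=0}^4\ell^{2k}\|V^{(k)}\|^2,\qquad[g]^2=\sum_{k=0}^4\ell^{2k}\int_\Gamma|g^{(k)}|^2$$

$$\mathcal B=[\Lambda V]^2+[V_3]^2+\ell^{1/2}[V]^2$$

Initially $\mathcal E\le Ch^4$. We argue by continuity, assuming

$$(3.18)\qquad\mathcal E\le h\ell^2$$

Sobolev's inequality at the scale $\ell$ gives

$$(3.19)\qquad\ell^k|V^{(k)}|\le C\ell^{-1}\mathcal E^{1/2}\le Ch^{1/2}\qquad(k\le2)$$

*Step 2. The boundary flux.* For $|\Re x|\le\eta_0$ take $\omega=|c_*/\rho_*|$. For $|\Re x|\ge2\eta_0$ take (3.8), evaluated on $\hat U(\Re x,t_0)$. In between, interpolate $\ln\omega$ with a smooth cutoff. Then $\nabla_{x,t}\omega=O(\tau^{-1/2})$. We claim that on $\Gamma$, for some $\beta>0$,

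$$(3.20)\qquad\mathcal Q(v)\ge3\beta\big(|\Lambda v|^2+|v_3|^2+\ell^{1/2}|v|^2\big)-C_1h^{1/2}|v|^2$$

By (3.1), (3.14) and (3.19), we may replace $B$ by $DF(\rho,u,0)$ evaluated on $U_1(x+ih)$, at a cost $O(h^{1/2})$. At this shifted point $\Re X=\gamma\tau^2$. Note also that $\dot\delta=\Im\lambda_*+2\gamma\tau$.

First use the weight $|c_*/\rho_*|$ on all of $|\Re x|\le2\eta_0$. The last square in (3.7) vanishes at $U_*$, so it is $O(|X|)$. By Lemma 4, for small $\eta_0$ the lowest eigenvalue is

$$\Im(\lambda-\lambda_*)-2\gamma\tau+O(|X|)\ge\tfrac12\beta_0|X|^{1/2}$$

The other two eigenvalues exceed $c_0/2$. The lowest eigenvector is within $O(|X|^{1/2})$ of the line $\Lambda v=v_3=0$. Since $|X|^{1/2}\ge\ell^{1/2}-h^{1/2}$, (3.20) follows for this weight.

Next use the weight (3.8) on all of $|\Re x|\ge\eta_0$. There $-\dot\delta+\Im u=c_0+O(\tau^{1/2})$. By (B), $\mathcal Q$ is uniformly positive if $\eta$ and $t_0-t_1$ are small. Since $c_\omega^2$ is convex in $\ln\omega$, uniform positivity survives the interpolation. This proves (3.20).

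*Step 3. Interior terms.* Each term of $\mathcal C_k$ is a bounded function times a product of derivatives of $V$ and $W^a$, of total order $k+1$. The product contains a factor $V^{(j)}$ with $j\le k$, and at least one other factor of positive order. By (3.14) and (3.19),

$$(3.21)\qquad\ell^k\|\mathcal C_k\|\le C\ell^{-1/2}\mathcal E^{1/2}\qquad(k\le4)$$

For $|\Re x|\le\eta_0$ we have $\langle v,(\rho_*/c_*,i,0)\rangle=\Lambda v$. On the line $\Im x=y$, the $L^2$ norm of $d^{-2}$ is $O((\ell+\delta-y)^{-3/2})$. Its integral in $y$ is $O(\ell^{-1/2})$, and so is $\|d^{-3/2}\|$. Thus Lemma 6, together with (3.9) for $g=\Lambda V^{(k)}$, gives

$$(3.22)\qquad\ell^k\iint_{\Sigma^+}|\langle\mathcal F^{(k)},V^{(k)}\rangle|\le Ch^2\ell^{-1/2}\Big(\tau^{-1/2}\|V^{(k)}\|+\|\Lambda V^{(k)}\|_{L^2(\Gamma)}\Big)$$

Insert (3.20)–(3.22) in (3.6). Using $\dot\ell\le0$ and Young's inequality, we obtain

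$$(3.23)\qquad\dot{\mathcal E}\le-2\beta\mathcal B+C_1h^{1/2}[V]^2+C\ell^{-1/2}\mathcal E+Ch^4\ell^{-1}+Ch^2(\ell\tau)^{-1/2}\mathcal E^{1/2}$$

*Step 4. The range $\tau\ge Kh^{1/2}$.* Choose $K$ so large that $C_1h^{1/2}\le\beta\ell^{1/2}$ in this range. Here $\ell\asymp\tau^2$. Since $\mathcal C_0=0$, the estimate for $E=\|V\|^2$ alone contains no term $\ell^{-1/2}E$:

$$\dot E\le C\tau^{-1/2}E+Ch^4\tau^{-2}+Ch^2\tau^{-3/2}E^{1/2}$$

As $\tau^{-1/2}$ is integrable, this yields $E\le Ch^4/\tau$.

By (3.10) with $b=\eta\ell$, we have $\ell^{-1/2}\mathcal E\le C\eta\mathcal B+C_\eta\ell^{-1/2}E$. The last term of (3.23) is at most $Ch^4\tau^{-2}+C\ell^{-1/2}\mathcal E$. For small $\eta$, (3.23) therefore reduces to $\dot{\mathcal E}\le Ch^4\tau^{-2}$. Hence

$$(3.24)\qquad\mathcal E\le Ch^4\ell^{-1/2}$$

*Step 5. The range $\tau\le Kh^{1/2}$.* Now $\ell\asymp h$, and the negative term in (3.20) must be absorbed by dispersion. The relation $\frac\varepsilon2\rho_x=\rho n$ holds for both $W$ and $W^a$. Subtracting,

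$$\tfrac\varepsilon2V_{1,x}=\rho^aV_3+(n^a+V_3)V_1$$

By (3.14) and (3.19), this gives $\varepsilon^2[V_{1,x}]^2\le C[V_3]^2+Ch[V]^2\le C\mathcal B$. Apply (3.11) with $b=\eta h$, and recall that $h^{5/2}=\varepsilon^2$:

$$h^{1/2}[V_1]^2\le C\eta^2\mathcal B+C_\eta h^{-1/2}\mathcal E$$

Also $[V]^2\le C[V_1]^2+C\mathcal B$. For small $\eta$ and $\varepsilon$, (3.23) becomes

$$\dot{\mathcal E}\le Ch^{-1/2}\mathcal E+Ch^3+Ch^{3/2}\tau^{-1/2}\mathcal E^{1/2}$$

This range has length at most $Kh^{1/2}$, and $\mathcal E\le Ch^{7/2}$ at its start. The same bound follows throughout, with a larger constant.

*Step 6. Conclusion.* We have proved (3.24) on the whole interval. It gives $\mathcal E\le Ch^{3/2}\ell^2$, which improves (3.18). By Lemma 7 the solution exists up to $t_0+\sigma_0h/c_0$, which proves (i). By (3.19),

$$(3.25)\qquad|W-W^a|\le Ch^2\ell^{-5/4}\le Ch^{3/4}=C\varepsilon^{3/5}$$

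Part (ii) follows from (3.14) and (3.25), since $\hat U$ is $\frac12$-Hölder in $t$ by Lemma 3.

In the region of (iii) we have $\tau\asymp h$ and $X=Z+(\sigma+1)h+O(h^{3/2})$. By (2.1), $U_j=U_0-2\Re(p_j\mathbf e)+O(h)$. Hence (3.13) gives $U^a=U_0-2\Re(p\,\mathbf e)+O(h)$, that is,

$$c_0(m^a-m_0)+iu^a=-p+O(h)$$

With (3.25), this is (2.3). □

3.5. **Proof of Proposition 2.** For part (iii), take $\delta=\Im x_*(t)-g$ with a small constant $g>0$. Then (2.2) follows from Lemma 4 near $x_0$, and from (B) elsewhere.

*Proof of (i).* Here $c=\rho$, $\nu=1$, $r=\rho+iu$, $\lambda=-ir$ and $s=r^\dagger$. The solution is

$$(3.26)\qquad r=\rho_{in}(y),\qquad y-x=it\rho_{in}(y)$$

Positivity of the Fourier transform gives $H''>0$. It also gives $|\rho_{in}(y)|\le H(\Im y)$, with equality only if $\Re y=0$.

Suppose $|\Im x|<\alpha-tH(\alpha)$, with $\alpha$ close to $\alpha_0$. By Rouché's theorem, (3.26) has a unique root in $\Sigma_\alpha$, and the root is simple. Thus $r$ and $s$ are holomorphic there, and $|\lambda|,|\mu|\le H(\alpha)$.

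The function $\hat\rho=(r+s)/2$ has positive real part. As $|\Re x|\to\infty$, both $\hat u$ and $\hat m-\ln\rho_{in}$ are $O(|\rho_{in}|)$. So $\hat U$ is regular on smaller closed strips.

Let $t_0=\alpha_0/H(\alpha_0)$. For real $|x|\ge\eta$ and $t\le t_0$, the inequality $|y-x|>t|\rho_{in}(y)|$ holds on $\partial\Sigma_{\alpha_0}$ with a uniform margin. Hence $\hat U$ is regular at these points too, with $\sup\hat\rho<H(\alpha_0)$.

At $x=0$ the root is imaginary, and increases to $i\alpha_0$ as $t\uparrow t_0$. At $(0,t_0)$ there is no other root in $\overline{\Sigma_{\alpha_0}}$. Indeed, an interior root would persist for $t<t_0$, and other boundary roots are excluded by the equality case. So $\hat U$ is continuous at $(0,t_0)$, and $c_0=H(\alpha_0)$.

Near this point write $r=H(\alpha)$ and $s=H(\alpha')$. Then

$$\mathsf t=\frac{\alpha+\alpha'}{H(\alpha)+H(\alpha')},\qquad\mathsf x=i\big(\alpha-\mathsf tH(\alpha)\big)$$

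This gives (A) and (B), with $a=\big(2H'(\alpha_0)^3/H''(\alpha_0)\big)^{1/2}>0$.

The branch point is $x_*=i(\alpha_*-tH(\alpha_*))$, where $tH'(\alpha_*)=1$. For (C), let $\alpha(t)$ stay just below $\alpha_*(t_1)$, with $\dot\alpha<0$. Then $\delta=\alpha-tH(\alpha)$ satisfies

$$\dot\delta=-H+\dot\alpha(1-tH')<-H$$

which implies (2.2).

Finally, $\operatorname{sech}^2x$ has a positive Fourier transform, and $|\arg\operatorname{sech}^2x|\le2|\Im x|$. For this datum $2\alpha_0\tan\alpha_0=1$, so $\alpha_0<\pi/4$ and the hypotheses hold. □

*Proof of (ii).* Rescale $t$ and $u$ in (1.3) so that $c(\rho_b)=1$, and let $r,s$ vanish at the unperturbed state. Let $\nu_b$ be the value of (1.4) at $\rho_b$. The hypothesis on $f$ gives $\nu_b>1/2$. Define the large number $L$ by $\frac12\nu_b\kappa Le^L=1$. Constants below do not depend on $L$.

With $\chi(y)=e^{|\Im y|-L}$, the data satisfy on $\Sigma_{L+4}$

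$$(3.27)\qquad\nu_br_{in},\ \nu_bs_{in}=L^{-1}\big(e^{-iy-L}+e^{iy-L}\big)+O(L^{-2}\chi(y))$$

*Step 1. Characteristic coordinates.* Put $r=r_{in}(y)$ and $s=s_{in}(y')$. We solve (3.2) in the variables $y,y'$ on the convex domain

$$|\Im y|<L+3,\qquad|\Im y'|<L+3,\qquad|\Re(y-y')|<3$$

On the diagonal we prescribe $\mathsf x=y$, $\mathsf t=0$ and $\mathsf t_y=-\mathsf t_{y'}=1/(\mu-\lambda)$. The equation for $\mathsf t$ has the form

$$\mathsf t_{yy'}=O(\chi(y')/L)\,\mathsf t_y+O(\chi(y)/L)\,\mathsf t_{y'}$$

Integrate it from the diagonal, in $y'$ to find $\mathsf t_y$ and in $y$ to find $\mathsf t_{y'}$. The segments have length $O(L)$, and the integral of $\chi$ over each is $O(1)$. The resulting linear operator therefore has norm $O(L^{-1/2})$ for the norm

$$\sup\frac{|\mathsf t_y|}{1+\sqrt L\chi(y)}+\sup\frac{|\mathsf t_{y'}|}{1+\sqrt L\chi(y')}$$

So a holomorphic solution exists. Substituting it once more into the integral equations gives $\mathsf t_y,\mathsf t_{y'}=O(1)$. Integrating the equations for $\mathsf x$, and using (1.4), we get

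$$(3.28)\qquad\begin{aligned}\mathsf x&=y-i\mathsf t\big(1+\nu_br_{in}(y)\big)+O(1/L)\\\mathsf x&=y'+i\mathsf t\big(1+\nu_bs_{in}(y')\big)+O(1/L)\end{aligned}$$

The errors are holomorphic functions of $(y,y')$.

*Step 2. The profile $G$.* Let $\xi_\pm=(t/L)e^{t-L\mp ix}$, with $t\ge0$ and $|\Im x|\le L+1-t$. Suppose that $\xi_\pm$ lie in the disc $|\xi|\le1/e$, or very close to it, and stay away from the point $1/e$. The implicit function theorem solves (3.28):

$$y=x+it+iG(\xi_+)+O(1/L),\qquad y'=x-it-iG(\xi_-)+O(1/L)$$

At these points the unused exponentials in (3.27) are $O(e^{-2t})$. Put $\varsigma=1-1/\nu_b\in(-1,1)$. Then

$$(3.29)\qquad i\lambda=1+t^{-1}\big(G(\xi_+)+\varsigma G(\xi_-)\big)+O(L^{-2}+L^{-1}e^{-2t})$$

*Step 3. Neighborhoods of the branch points.* Put $y=i(L+\alpha)$ and $y'=-i(L+\alpha')$. For small $\alpha,\alpha'$, (3.28) gives

$$\mathsf t=L+\tfrac12\big(\alpha-e^\alpha+\alpha'-e^{\alpha'}\big)+O(1/L)$$

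This function has a unique, nondegenerate critical point near the origin. By uniqueness it corresponds to real values $x_0=O(1/L)$ and $t_0=L-1+O(1/L)$. On the branch of Step 2 we find $a=\sqrt2\,(\nu_bL)^{-1}(1+o(1))$. So the conditions on $\nu$ and $a$ in (B) hold.

The proofs of Lemmas 3 and 4 apply with $(\alpha,\alpha')$ as characteristic coordinates. In these coordinates $\mathsf x$, $\mathsf t-L$ and $L(\lambda+i)$ converge as $L\to\infty$. Hence the lemmas hold for $t_0-t\le\tau_0$ and $|x-x_0|\le\eta_0$, with $\tau_0,\eta_0$ independent of $L$, and with $\beta_0\ge C^{-1}/L$.

Now let $L/2\le t\le t_0-\tau_0$, with $\xi_+$ near $1/e$. The second equation in (3.28) is then nondegenerate in $y'$. Eliminating $y'$ leaves $x$ as a holomorphic function of $y$, within $O(1/L)$ of $y-it-i(t/L)e^{-iy-L}$. It has one simple critical point in a fixed neighborhood, with critical value $x_*(t)$. There $\mathsf t_y=0$, so $\dot x_*=\lambda_*$. Inverting near this point gives

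$$i(\lambda-\lambda_*)=-t^{-1}\sqrt{2X}\,\big(1+o(1)+O(|X|^{1/2})\big)$$

These local branches agree with that of Step 2 on overlaps, since all are close to the same simple root. Together they give (A), and regularity for $|\Im x|<\Im x_*(t)$ when $t\ge L/2$.

*Step 4. Positivity.* On the line $|\xi_+|=1/e$, with $|\xi_-|\le|\xi_+|$,

$$\Re\big(G(\xi_+)+\varsigma G(\xi_-)\big)=\sum_{k\ge1}\frac{k^{k-1}}{k!}\big(|\xi_+|^k+\varsigma|\xi_-|^k\big)\cos(k\Re x)$$

All the coefficients are positive. So the sum falls below its value at $\Re x=0$ by at least $(1-|\varsigma|)(1-\cos\Re x)/e$. Combining this with (3.29) and Step 3, we find $\beta_1,\eta>0$ such that

$$(3.30)\qquad\Im(\lambda-\lambda_*)\ge\beta_1L^{-1}|X|^{1/2}$$

for $L/2\le t<t_0$, $|\Im X|\le\pi$ and $0\le\Re X\le\eta\min(1,t_0-t)$. Letting $t\to t_0$ proves the rest of (B).

*Step 5. Condition (C).* Since $\Im\mu\approx1$, only $\lambda$ matters in (2.2). On $[L/2,t_1]$ take

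$$\delta=\Im x_*-\big(g+\gamma_1(t_1-t)/L\big)^2$$

where $\gamma_1<\beta_1/2$ is small and fixed, and $g>0$ is arbitrarily small. Then (3.30) gives (2.2).

At $t=L/2$ the edge of this strip is a fixed distance below the branch point. On $[0,L/2]$ we continue it by

$$\delta=L+\alpha-t-\frac tLe^\alpha,\qquad\dot\alpha=-\frac\eta L-L^{-1/2}e^{-t}$$

choosing $\alpha(L/2)<\ln2$ so that $\delta$ is continuous. For small $\eta$, the number $w=(t/L)e^\alpha$ stays below a constant smaller than $1$.

On the line $\Im x=\delta$, positivity gives $\Re G(\xi_+)\le G(|\xi_+|)=w$, while $G(\xi_-)/t$ is exponentially small. By (3.29),

$$-\Im\lambda\le1+e^\alpha/L+O(L^{-2}+L^{-1}e^{-2t})$$

On the other hand, $-\dot\delta=1+e^\alpha/L+(1-w)|\dot\alpha|$. So (2.2) holds for large $L$. □

## Appendix A. Local existence in a shrinking strip

Here $\varepsilon$ is fixed, and $W^a$, $\delta$ are as in either part of the time interval in § 3.4.

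**Lemma 7.** *Suppose that at some time $V=V^\dagger$ is holomorphic, lies in $H^k(\Sigma_\delta)$ for every $k$, and $\frac\varepsilon2\rho_x=\rho n$. Then (1.2) has a unique local solution with the same properties. It continues as long as $\|V\|_{H^4}$ is bounded, $\rho$ stays in a compact subset of the domain of $f$, and*

$$(A.1)\qquad-\dot\delta+\Im u-|n|\ge\mathrm{const}>0\qquad\text{on }\Gamma$$

*Proof.* Replace $f(\rho)_x$ in (1.2) by the zeroth order term $2\varepsilon^{-1}\rho f'(\rho)n$. This removes $f'$ from the principal matrix. For a small constant weight $\omega$, (A.1) then makes $\mathcal Q$ positive.

Add $\varkappa V_{xx}$, with $\varkappa>0$, to the right side of the equation for $V$. The Fourier multiplier $\exp\big(t(\varkappa+\frac\varepsilon2J)\partial_x^2\big)$ acts on each horizontal line and preserves holomorphy. It gains one derivative at the cost $(\varkappa t)^{-1/2}$. Since $\delta$ decreases, Duhamel's formula is a contraction in holomorphic $H^4(\Sigma_{\delta(t)})$ for short times. Higher regularity persists.

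The added term is dissipative. The computation of Lemma 5 and Moser's inequalities give, for every $k$,

$$\frac d{dt}\|V\|_{H^k}^2\le C_k\big(1+\|V\|_{H^k}^2\big)$$

uniformly in $\varkappa$, as long as the three stated conditions hold. These persist for a time independent of $\varkappa$, since the $H^4$ norm bounds $V_t$ pointwise. Letting $\varkappa\to0$ gives a solution and the continuation criterion. The estimate with $k=0$ gives uniqueness.

The defect $e=\frac\varepsilon2\rho_x-\rho n$ satisfies $e_t+ue_x+2u_xe=0$. By (A.1) and the same energy identity, $e=0$. So the solution satisfies the original system (1.2). □

In § 3.4, (A.1) holds on $[0,t_1]$ by (2.2). It holds afterwards because $-\dot\delta+\Im u$ is close to $c_0$ and $n$ is small.

On the real axis the first equation in (1.2) preserves the positivity and the integral of $\rho$. Define $S$ by

$$S_x=u,\qquad S_t=f(\rho)-\tfrac12u^2+\tfrac12n^2+\tfrac\varepsilon2n_x,\qquad S(\cdot,0)=S_{in}$$

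Then $\sqrt\rho\,e^{iS/\varepsilon}$ is a smooth $H^1$ solution of (1.1). By uniqueness in that class, it is $\psi$.
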